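\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ext}{{\rm ext}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\id}{{\rm id}}
\newcommand{\kg}{\mathcal{G}}

\begin{document}

\title{Geometric isogenies of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two complex projective K3 surfaces are isogenous if and only if one surface maps onto both of them with the same degree and the same ramification divisor. Moreover, such correspondences approximate, to any order, every local isomorphism that respects the two-forms. In particular, Mumford's condition is the only closed condition satisfied by the jets of rational equivalences between points of a K3 surface.
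\end{abstract}
\maketitle

Two complex projective K3 surfaces $X$ and $X'$ are called isogenous if there is a Hodge isometry $\psi:T(X)_\QQ\to T(X')_\QQ$ of their rational transcendental lattices. The problem of describing this relation geometrically goes back to \v Safarevi\v c \cite{Sh}. By work of Buskin \cite{Bu} and Huybrechts \cite{Hu}, the class of $\psi$ is a rational combination of classes of algebraic cycles. For abelian varieties much more is true, as isogenous ones have a common unramified cover. We prove an analogue for K3 surfaces, in which the two covers ramify along the same divisor.

Let $\omega$ and $\omega'$ be non-zero holomorphic two-forms on $X$ and $X'$. Following Voisin \cite{V1}, a \emph{$K$-correspondence} between $(X,\omega)$ and $(X',\omega')$ is a smooth connected projective surface $\Sigma$ with surjective morphisms $f:\Sigma\to X$ and $g:\Sigma\to X'$ such that
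$$f^*\omega=g^*\omega'.$$
Its \emph{branches} are the germs $g\circ f^{-1}$ at the points where $f$ is \'etale. They are exactly the germs of biholomorphic maps $\varphi$ with $\varphi^*\omega'=\omega$ whose graph lies in an algebraic surface.

\begin{theorem}\label{thm:main}
Let $X$ and $X'$ be complex projective K3 surfaces, let $\psi:T(X)_\QQ\to T(X')_\QQ$ be a Hodge isometry, and put $\omega'=\psi(\omega)$.

i) There exists a $K$-correspondence between $(X,\omega)$ and $(X',\omega')$.

ii) For every $k\geq0$, the $k$-jets of branches of such correspondences are dense, in the classical topology, among the $k$-jets of all local biholomorphic maps $\varphi$ from $X$ to $X'$ with $\varphi^*\omega'=\omega$.

iii) For $X=X'$ and $\psi=\id$, assertion ii) remains true if one only allows correspondences for which $f(s)$ and $g(s)$ are rationally equivalent for all $s\in\Sigma$.
\end{theorem}

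\begin{corollary}\label{cor:char}
Two complex projective K3 surfaces are isogenous if and only if there is a smooth connected projective surface which maps onto both by morphisms of the same degree and with the same ramification divisor.
\end{corollary}

The equation $f^*\omega=g^*\omega'$ is much stronger than asking that $g_*f^*\omega$ be a multiple of $\omega'$, which is what the algebraicity of $\psi$ provides. It says that the image of $\Sigma$ in $X\times X'$ is Lagrangian. On the other hand, one cannot expect $\Sigma$ to be the graph of a rational map; see \cite{BSV} for a comparison of isogenies and rational maps.

Self-correspondences of this kind were constructed in \cite{V1}. For untwisted Fourier--Mukai partners, i) is implicit in the work of O'Grady \cite{OG}, Voisin \cite{V2}, and Shen, Yin and Zhao \cite{SYZ} on second Chern classes. To treat arbitrary $\psi$, we factor it into reflections and realize each factor by a moduli space of twisted sheaves, as in \cite{Bu,Hu}. The statement on zero-cycles that is then needed is closely related to the twisted version of \cite{SYZ} due to Chen, Li, Zhang and Zhang \cite{CLZZ}. We prove it directly, by a dimension count modelled on \cite{V2}.

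Assertion iii) is an approximate converse to Mumford's theorem \cite{Mum}, according to which a local map that preserves the rational equivalence class of every point preserves $\omega$. For $k=0$ and general $X$, it is due to Maclean \cite{Mac}, whose use of elliptic curves we follow. The new point for $k>0$ is that the constant cycle multisections of a family of elliptic curves on $X$ generate a group of infinite rank. The translations by these multisections then play the role of the shears of Anders\'en and Lempert \cite{AL}.

The theorem does not classify all $K$-correspondences. An arbitrary one induces a Hodge similarity with multiplier $\deg(f)/\deg(g)$, and we do not decide which similarities with non-square multiplier occur.

\section{Proof}

Chow groups have rational coefficients. For zero-cycles on a K3 surface nothing is lost, by Roitman's theorem. Recall from \cite{BV} that all points on rational curves in $X$ have the same class $o_X$, and that every product of two divisors is a multiple of $o_X$. We write $\bar x=[x]-o_X$ and $O_x=\{y\in X\mid[y]=[x]\}$. A \emph{constant cycle curve} is an integral curve all of whose points have class $o_X$. Density always refers to the classical topology.

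We shall often use two facts from \cite{Mum}. Let $Y$ be a smooth variety, $\Gamma\in\CH^2(Y\times X)$, and $z\in\CH^2(X)$. Then $\{y\mid\Gamma_*[y]=z\}$ is a countable union of Zariski closed subsets, and if it is all of $Y$, then $\Gamma^*\omega=0$. In particular, there are only countably many constant cycle curves on $X$.

Write $(X,\omega)\sim(X',\omega')$ if there is a $K$-correspondence between the two. This is an equivalence relation: for transitivity, resolve a component of the fibre product that dominates the middle surface.

\subsection{}\label{sec:ell}
By Chen and Gounelas \cite{CG}, every complex projective K3 surface carries infinitely many one-dimensional families of curves of geometric genus one with non-constant $j$-invariant. Fix two different ones. For $i=1,2$ we obtain a smooth projective surface $E_i$, a non-isotrivial genus one fibration $\pi_i:E_i\to C_i$, and a surjective morphism $p_i:E_i\to X$. Let $e_i$ be the push-forward of the class of a fibre. The classes $e_i$ are nef. Moreover $(e_1.e_2)>0$, since a general point lies on two distinct integral curves, one from each family.

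The zero divisor of $p_i^*\omega$ has degree zero on the fibres, so it is vertical. Hence $p_i$ contracts no horizontal curve. Also, there is a non-empty Zariski open set $C_i^\circ\subset C_i$ such that $\pi_i$ is smooth and $p_i$ is \'etale on $E_i^\circ=\pi_i^{-1}(C_i^\circ)$.

A fibre of $\pi_2$ over a pole of the $j$-invariant consists of rational curves. So there is a rational curve $R\subset X$ with $(R.e_1)>0$, and $p_1^{-1}(R)$ has a horizontal component. The same holds with the indices exchanged. After base change and resolution, we may therefore assume that $\pi_i$ has a zero section whose points are mapped to points of class $o_X$. For $a,b$ in the same smooth fibre, Abel's theorem then gives
\begin{equation}\label{eq:add}
\overline{p_i(a+b)}=\overline{p_i(a)}+\overline{p_i(b)}.
\end{equation}
Thus the torsion multisections yield infinitely many constant cycle curves. Furthermore, $(p_i\circ[m])^*\omega=m\,p_i^*\omega$ for all integers $m\neq0$, and hence
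\begin{equation}\label{eq:scale}
(X,\omega)\sim(X,\lambda\omega)\quad\text{for all }\lambda\in\QQ^*.
\end{equation}

The following extends the result of \cite{Mac} to all surfaces and all points, by essentially the same argument.

\begin{proposition}\label{prop:dense}
For every $x\in X$, the set $O_x$ is dense in $X$.
\end{proposition}

\begin{proof}
If a curve of geometric genus at most one meets $O_x$, then it meets it in a dense subset, because the torsion points of an elliptic curve are dense. The point $x$ lies on such a curve $D$, namely on a component of the image of a fibre of $\pi_1$. If $(D.e_1)=(D.e_2)=0$, then $(D.D)<0$ by the Hodge index theorem. In this case $D$ is rational, $[x]=o_X$, and we replace $D$ by $R$.

So we may assume that $O_x\cap D$ is dense in $D$ and that $(D.e_i)>0$ for some $i$. Then $p_i^{-1}(D)$ has a horizontal component, which necessarily dominates $D$. Therefore $p_i^{-1}(O_x)$ meets the fibres over a dense subset of $C_i$. It is dense in every smooth fibre that it meets, and hence in $E_i$.
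\end{proof}

\subsection{}
We next reduce i) to the case of a reflection. Let $\Lambda=H^2(X,\ZZ)$ and let $b\in\Lambda$ with $(b.b)=2r\neq0$. The reflection in $b$ is $s_b(a)=a-(a.B)\,b$, where $B=b/r$. Let $\alpha$ be the Brauer class defined by $B$. The twisted Mukai lattice $\widetilde H(X,B,\ZZ)$ of \cite{HS} has period $\omega_B=(0,\omega,(B.\omega))$. The vector $$v=\pm(r,b,1)$$ is primitive, isotropic and orthogonal to $\omega_B$. We choose the sign so that its rank $n=|r|$ is positive.

By Yoshioka \cite[Thm.\ 3.16, Thm.\ 3.19]{Yo}, for a generic polarization the moduli space $M$ of stable $\alpha$-twisted sheaves with Mukai vector $v$ is a projective K3 surface, and the Mukai homomorphism
$$\theta:v^\perp/\ZZ v\to H^2(M,\ZZ)$$
is a Hodge isometry. Put $\omega_M=\theta(\omega_B)$.

\begin{proposition}\label{prop:refl}
One has $(X,\omega)\sim(M,\omega_M)$.
\end{proposition}

Let us see that this implies i). For $(\rho,a,s)\in v^\perp$ one has $(a.b)=\rho+rs$, and hence $(a-sb)^2=a^2-2\rho s$. So $(\rho,a,s)\mapsto a-sb$ defines an isometric embedding $v^\perp/\ZZ v\to\Lambda$. It is bijective, since both lattices are unimodular of rank $22$, and it sends $\omega_B$ to $s_b(\omega)$. Thus $M$ has a marking by $\Lambda$ under which $\omega_M$ becomes $s_b(\omega)$.

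By Witt's theorem, $\psi$ extends to an isometry $H^2(X,\QQ)\to H^2(X',\QQ)$. After marking $X'$, this is an element of ${\rm O}(\Lambda_\QQ)$, and so a product of reflections. Apply the proposition to each factor in turn. We obtain $(X,\omega)\sim(X'',\omega'')$ together with a Hodge isometry $H^2(X'',\ZZ)\cong H^2(X',\ZZ)$ sending $\omega''$ to $\omega'$. By the global Torelli theorem, there is an isomorphism $X''\cong X'$ identifying $\omega''$ with $\pm\omega'$. Now i) follows from (\ref{eq:scale}).

\subsection{}
We prove Proposition \ref{prop:refl}. Denote by $F_y$ the sheaf corresponding to $y\in M$. Choose a quasi-universal family $\mathcal F$, with fibres $F_y^{\oplus l}$, and a locally free $\alpha$-twisted sheaf $G$ of rank $m>0$. The sheaf $\mathcal F\otimes G^\vee$ is untwisted, and we set
$$\Gamma=\tfrac1l\,\ch_2(\mathcal F\otimes G^\vee)\in\CH^2(M\times X).$$
Then $\Gamma_*[y]=\ch_2(F_y\otimes G^\vee)$, and $\Gamma^*\omega=\pm m\,\omega_M$ by the definition of $\theta$.

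It is enough to find $\lambda\in\QQ^*$ and $z\in\CH^2(X)$ such that the equation
\begin{equation}\label{eq:point}
\Gamma_*[y]=\lambda[x]+z
\end{equation}
has a solution $x\in X$ for all $y$ in a set that is not contained in countably many curves. Indeed, the solutions $(x,y)$ form a countable union of closed subvarieties, so they contain a surface dominating $M$. On its resolution $\Sigma$ we get $\lambda f^*\omega=\pm m\,g^*\omega_M$. This form is non-zero, so $f$ is surjective, and (\ref{eq:scale}) concludes the proof.

Suppose first that no $F_y$ is locally free. Write $F=F_y$ and $T=F^{\vee\vee}/F\ne0$. Mukai's inequality, in the form \cite[Lem.\ 2.7]{HMS}, applies to the triangle $T[-1]\to F\to F^{\vee\vee}$, because ${\rm Ext}^i(T,F^{\vee\vee})=0$ for $i\leq1$. It gives
$$\ext^1(T,T)+\ext^1(F^{\vee\vee},F^{\vee\vee})\leq\ext^1(F,F)=2.$$
Since $\ext^1(T,T)=2\dim\Hom(T,T)$, the sheaf $T$ is the structure sheaf of a point $x$, and $F^{\vee\vee}$ is rigid. We have $\Gamma_*[y]=\ch_2(F^{\vee\vee}\otimes G^\vee)-m[x]$. As there are only countably many rigid twisted bundles, (\ref{eq:point}) follows.

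Now suppose that the open set $M^\circ\subset M$ of locally free sheaves is non-empty, and fix $y\in M^\circ$. By \ref{sec:ell}, applied to $M$, there is a smooth locally closed curve $A\subset M^\circ$ all of whose points have class $o_M$. Choose a line bundle $L$ on $X$ which is so ample that the following hold for all $a\in A$:
\begin{itemize}
\item $F_a^\vee\otimes F_y\otimes L$ is globally generated and has no higher cohomology;
\item $H^i(F_y^\vee\otimes F_a\otimes L^{-1})=0$ for $i=0,1$.
\end{itemize}
Since $v^2=0$ and $c_1(F_a^\vee\otimes F_y)=0$, Riemann--Roch gives
$$\dim\Hom(F_a\otimes L^{-1},F_y)=n^2(L.L)/2=h-1,$$
where $h$ is the genus of a curve in $|L^n|$. By Bertini's theorem for degeneracy loci, a general homomorphism $s$ fits into an exact sequence
$$0\to F_a\otimes L^{-1}\stackrel{s}{\to} F_y\to Q\to0,$$
where $Q$ is a twisted line bundle on a smooth connected curve $D\in|L^n|$. The pairs $(a,\CC s)$ form a family of dimension $h-1$.

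The second condition on $L$ shows that $\Hom(F_y,Q)=\Hom(F_y,F_y)=\CC$. So $Q$ determines $(a,\CC s)$. Let $N$ be the determinant of the untwisted rank $m$ bundle $Q\otimes G^\vee|_D$ on $D$. The pair $(D,N)$ determines $Q$ up to an $m$-torsion line bundle. Hence the pairs $(D,N)$ also form a family of dimension $h-1$.

Fix $j$ such that $d=\deg(N\otimes L^j|_D)>2h$. Then $d>(D.D)$, so a reduced divisor $Z\in|N\otimes L^j|_D|$, considered as a subset of $X$, determines $D$ and $N$. These divisors therefore sweep out a subvariety of the symmetric product $X^{(d)}$ of dimension
$$(h-1)+(d-h)=d-1.$$
By Grothendieck--Riemann--Roch for $D\subset X$, we have, modulo products of divisors,
$$[Z]\equiv\ch_2(Q\otimes G^\vee)\equiv\Gamma_*[y]-\Gamma_*[a].$$
So all the cycles $Z$ have the same class $\Gamma_*([y]-o_M)+d\,o_X$. We now use the following special case of \cite[Thm.\ 2.1]{V2}.

\begin{theorem}[Voisin]
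If a subvariety of $X^{(d)}$ of dimension $d-1>0$ consists of rationally equivalent cycles, then their class is $[x]+(d-1)\,o_X$ for some $x\in X$.
\end{theorem}

It yields $\Gamma_*[y]=[x]+\Gamma_*o_M-o_X$. This is (\ref{eq:point}), so Proposition \ref{prop:refl} and part i) of the theorem are proved.

\begin{proof}[Proof of Corollary \ref{cor:char}]
For a correspondence as in i), both ramification divisors equal the divisor of $f^*\omega$. Integrating $f^*(\omega\wedge\bar\omega)=g^*(\omega'\wedge\bar\omega')$ shows that the degrees agree, since $\psi$ is an isometry.

Conversely, if the ramification divisors agree, then $f^*\omega$ and $g^*\omega'$ are proportional. The smallest rational subspace of $H^2(\Sigma,\QQ)$ whose complexification contains them is $f^*T(X)_\QQ=g^*T(X')_\QQ$. The resulting isomorphism of Hodge structures is an isometry if the degrees agree.
\end{proof}

\subsection{}
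We turn to iii). Let $\pi:E\to C$, $p:E\to X$ be one of the two families. For $t\in C^\circ$, let $S_t$ be the set of germs at $t$ of holomorphic sections $s$ of ${\rm Lie}(E^\circ/C^\circ)$ such that all values of $p\circ\exp(s)$ have class $o_X$. By (\ref{eq:add}), $S_t$ is a $\QQ$-vector space, and it contains the periods. For $s\in S_t$, the germ $\exp(s)$ lies on one of countably many algebraic curves, so it defines a point of $E$ over $\overline{\CC(C)}$. Let $W_t$ be the real span of $S_t$ in the space of germs. We write $W_{i,t}$ when the family has to be specified.

\begin{lemma}\label{lem:manin}
Let $s$ be a germ for which $\exp(s)$ is algebraic.

i) If $s$ is a real combination of periods, then $\exp(s)$ is torsion.

ii) If $s\in W_t$, then $s\in S_t$.
\end{lemma}

\begin{proof}
Let $P_1,\ldots,P_l$ be linearly independent points over $\overline{\CC(C)}$. They are sections over a finite \'etale cover $\widetilde C$ of an open subset of $C^\circ$. The monodromy of their logarithms defines classes $\delta(P_j)\in H^1(\widetilde C,\mathbb V)$, where $\mathbb V$ is the local system of periods. As the family is not isotrivial, $\delta$ is injective modulo torsion. This is a form of Manin's theorem of the kernel, see \cite{CZ}.

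If $\sum\rho_j\log P_j$, with $\rho_j\in\RR$, is a real combination of periods, then $\sum\rho_j\delta(P_j)=0$ in $H^1(\widetilde C,\mathbb V_\RR)$, and so all $\rho_j$ vanish. This proves i). In ii), it shows that a non-zero multiple of $\exp(s)$ lies in $\exp(S_t)$, and we conclude by (\ref{eq:add}).
\end{proof}

\begin{lemma}\label{lem:jets}
Let $W$ be an infinite-dimensional real vector space of germs of holomorphic functions at $0\in\CC$, and let $k\geq0$. Then there are finitely many elements of $W$ whose $k$-jets at $t$ span $\CC^{k+1}$ over $\RR$, for all $t$ in a dense open subset of a neighbourhood of $0$.
\end{lemma}

\begin{proof}
Put $s^*(u)=\overline{s(\bar u)}$ and consider the vectors
$$\big(s(t),\ldots,s^{(k)}(t),s^*(u),\ldots,s^{*(k)}(u)\big),\qquad s\in W.$$
The real rank of a finite set of jets at $t$ is the complex rank of the corresponding vectors at $u=\bar t$. A holomorphic germ in $(t,u)$ that vanishes on $u=\bar t$ is zero. So if the assertion fails, these vectors span a proper subspace over the field of meromorphic germs in $(t,u)$. Then there are holomorphic germs $a_j,b_j$, not all zero, such that
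$$\sum_j a_j(t,u)\,s^{(j)}(t)=\sum_j b_j(t,u)\,s^{*(j)}(u)\quad\text{for all }s\in W.$$
By symmetry we may assume that some $a_j$ is non-zero. Compare the coefficients of a power of $u$ that occurs in it. We find a non-zero linear differential operator in $t$ that maps $W$ into a fixed finite-dimensional space. Its kernel is finite-dimensional too, which is a contradiction.
\end{proof}

\subsection{}
On each component of $E_1\times_XE_2$ that dominates $X$, the map to $C_1\times C_2$ is dominant, as the two families are different. So there is a non-empty Zariski open set $U\subset X$ with the following properties: both $p_i$ are finite over $U$, one has $p_i^{-1}(U)\subset E_i^\circ$, and any two local branches of the two families are transversal on $U$.

Say that $E_i$ has \emph{positive rank} if it contains a horizontal, non-torsion integral curve whose image in $X$ is a constant cycle curve.

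\begin{lemma}\label{lem:posrank}
The family $E_2$ has positive rank, and so does $E_1$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $E_2$. Suppose that it does not have positive rank. Choose a smooth fibre $F$ of $\pi_1$ whose image meets $U$ and is not a constant cycle curve. Let $A$ be a component of $F\times_Xp_2^{-1}(U)$. It is a smooth curve and dominates both $F$ and $C_2$. The abelian scheme $F\times(E_2\times_{C_2}A)$ over $A$ has a tautological section $(P_1,P_2)$. Neither $P_i$ is torsion, by (\ref{eq:add}) and the choice of $F$. One factor is constant and the other is non-isotrivial, so they are not isogenous. Hence the multiples of $(P_1,P_2)$ are Zariski dense.

By the relative Manin--Mumford theorem \cite{MZ,GH}, a section with Zariski dense multiples of an abelian surface scheme over a complex curve takes torsion values at only finitely many points. We shall find infinitely many.

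Let $a\in A$ be one of the infinitely many points at which $P_1$ is torsion. Then $P_1(a)$ lies on an integral torsion multisection $T\subset E_1$, and $P_2(a)$ lies on a curve $T'\subset E_2$ mapping onto the constant cycle curve $p_1(T)$. If $T'$ is horizontal, then it is torsion by assumption, and so is $P_2(a)$.

If $T'$ is vertical, then $p_1(T)$ is the image of a fibre of $\pi_2$, and the degree of $T$ over $C_1$ is at most $(e_1.e_2)$. The monodromy group of $\pi_1$ has finite index in ${\rm SL}_2(\ZZ)$, so there are only finitely many torsion multisections of bounded degree. Thus this case occurs for only finitely many $a$, and we have a contradiction.
\end{proof}

\begin{proposition}\label{prop:full}
For $i=1,2$ and every $k$, the set of $t\in C_i^\circ$ for which $W_{i,t}$ surjects onto the $k$-jets of sections at $t$ is open and dense.
\end{proposition}

\begin{proof}
We may take $i=1$. Openness is clear. By Lemma \ref{lem:jets}, it suffices to show that $W_{1,t}$ is infinite-dimensional for a dense set of $t$.

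Use local coordinates $(u,w)$ on $E_2^\circ$, where $u$ is a coordinate on the base and $w\in\CC/(\ZZ+\ZZ\tau(u))$. By Lemma \ref{lem:posrank}, near all but finitely many points of $C_2^\circ$ there is a non-torsion local section $w=s(u)$ which is mapped into a constant cycle curve. Write $s=b_1+b_2\tau$ with real analytic, real-valued functions $b_1,b_2$. By Lemma \ref{lem:manin}, i), they are not both constant. Since
$$db_1+\tau\,db_2=(s'-b_2\tau')\,du,$$
the function $\sigma=s-b_1(u_0)-b_2(u_0)\tau$ has a simple zero at $u_0$ for all $u_0$ in a dense open set.

Let $x\in U$ be the image of a point $(u_0,w_0)$ with such a $u_0$, and assume $[x]\neq o_X$. These points $x$ are dense in $X$. Let $\sigma_0$ be the real combination of $1$ and $\tau$ with $\sigma_0(u_0)=w_0$, and consider the curves
$$w=\sigma_0(u)+m\,\sigma(u),\qquad m\gg0.$$
Apply the implicit function theorem to $\sigma(u)=(w-\sigma_0(u))/m$. It shows that, over a fixed disc around $w_0$, these curves are graphs $u=h_m(w)$, with $h_m\to u_0$ uniformly. Each $\sigma_0+m\sigma$ is a uniform limit of rational combinations of $1,\tau,s$, and these define constant cycle curves. Hence a disc $\Delta$ through $x$ in the image of the fibre $\{u=u_0\}$ is a uniform limit of discs contained in constant cycle curves.

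Choose a preimage of $x$ in $E_1$, lying over $t\in C_1^\circ$ say, and lift all these discs. By transversality, after shrinking, they are the graphs of exponentials of sections over one fixed disc around $t$. So the section $s_\Delta$ corresponding to $\Delta$ is a uniform limit of sections whose germs lie in $S_t$. If $W_{1,t}$ were finite-dimensional, it would contain $s_\Delta$. But $\exp(s_\Delta)$ is algebraic, so Lemma \ref{lem:manin}, ii) would give $[x]=o_X$. Thus $W_{1,t}$ is infinite-dimensional, and the points $t$ obtained in this way are dense.
\end{proof}

\subsection{}
Let $\kg$ be the set of germs of biholomorphic maps $\varphi$ between open subsets of $X$ such that $[\varphi(x)]=[x]$ identically. The set $\{(x,y)\mid[x]=[y]\}$ is a countable union of closed subvarieties of $X\times X$. They are isotropic for ${\rm pr}_1^*\omega-{\rm pr}_2^*\omega$, so they have dimension at most two. By Baire's theorem, the graph of an element of $\kg$ lies in one of them. Thus the elements of $\kg$ are precisely the branches allowed in iii). Moreover, over a very general point $x$ these subvarieties are either empty or \'etale. For such $x$, every $y\in O_x$ is therefore of the form $\varphi(x)$ with $\varphi\in\kg$.

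Let $\overline\kg$ be the set of germs which, on some neighbourhood, are uniform limits of maps with germs in $\kg$. It is closed under composition, and jets of its elements are limits of jets of elements of $\kg$.

Fix $k\geq1$. Let $x\in U$ be a very general point having preimages in $E_1$ and $E_2$ that lie over the dense open sets of Proposition \ref{prop:full}. Identify neighbourhoods of these three points. Local coordinates $t$ on $C_1$ and $u$ on $C_2$, vanishing at $x$, then form a coordinate system on $X$.

Let $J$ be the group of $k$-jets of germs that fix $x$ and preserve $\omega$. It is a connected Lie group, as one sees by rescaling in Darboux coordinates. Its Lie algebra is $\mathfrak m_x^2/\mathfrak m_x^{k+2}$ with the Poisson bracket. We claim that every element of $J$ is the jet of an element of $\overline\kg$.

By (\ref{eq:add}), translation in the fibres of $\pi_1$ by a small section with germ in $S_0$ belongs to $\kg$. Approximating real coefficients by rational ones, we see that translation by any $s\in W_{1,0}$ with $s(0)=0$ belongs to $\overline\kg$. On $E_1$ one has $p_1^*\omega=a(t)\,dt\wedge dw$, where $w$ is a linear fibre coordinate and $a(0)\neq0$. So the translations by the real multiples of $s$ form the flow of a Hamiltonian $H(t)$ with $H'=\pm as$. By Proposition \ref{prop:full}, we obtain in this way all $H\in t^2\CC[t]$ modulo $\mathfrak m_x^{k+2}$. The second family likewise gives all of $u^2\CC[u]$. Now
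$$\{t^i,u^j\}=ij\,\{t,u\}\,t^{i-1}u^{j-1},$$
and $\{t,u\}$ is a unit. The brackets with $i,j\geq2$ therefore span the ideal $(tu)$ modulo $\mathfrak m_x^{k+2}$. Since $\mathfrak m_x^2$ is spanned by this ideal and the pure powers of $t$ and $u$, our Hamiltonians generate the Lie algebra of $J$ over $\RR$. Their one-parameter subgroups thus generate $J$, which proves the claim.

It follows that for every $y\in O_x$, every $k$-jet of a map that preserves $\omega$ and sends $x$ to $y$ comes from $\overline\kg$. By Proposition \ref{prop:dense}, the pairs $(x,y)$ so obtained are dense in $X\times X$. The space of all $k$-jets of maps preserving $\omega$ is a fibre bundle over $X\times X$, and iii) follows.

For ii), fix one correspondence as in i). Every point $y$ in a dense open subset of $X'$ is the target of one of its branches $\beta$. Let $\varphi$ be a germ with target $y$ and $\varphi^*\omega'=\omega$. By iii), the jet of $\beta^{-1}\circ\varphi$ is a limit of jets of germs $\varphi_j\in\kg$. The germs $\beta\circ\varphi_j$ have algebraic graphs and pull $\omega'$ back to $\omega$. So they are branches of $K$-correspondences, and their jets converge to that of $\varphi$. This completes the proof of Theorem \ref{thm:main}.

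\subsection{}
We record two further consequences.

\begin{corollary}
On every complex projective K3 surface and for every $k$, the $k$-jets of constant cycle curves are dense among the $k$-jets of all smooth germs of curves.
\end{corollary}

\begin{proof}
This follows from Proposition \ref{prop:full}, since the $\QQ$-vector space of jets of elements of $S_t$ is dense in its real span.
\end{proof}

\begin{corollary}
Let $M$ be a smooth projective moduli space of stable sheaves on a complex projective K3 surface $X$. Then every rational equivalence class of points of $M$ is dense in $M$.
\end{corollary}

\begin{proof}
Let $\dim M=2n>0$. By \cite{OG,V2,SYZ}, for every $F\in M$ one has $c_2(F)\equiv[x_1]+\cdots+[x_n]$ modulo $o_X$ for suitable points $x_i$. Hence there is an irreducible closed subvariety $Z\subset M\times X^n$, mapping onto $M$, on which this relation holds. By Mumford's theorem, the symplectic forms of the two factors are proportional on $Z$, so $Z$ maps onto $X^n$ as well.

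Given $F$, choose $(F,x_1,\ldots,x_n)\in Z$. By Proposition \ref{prop:dense}, the preimage of $O_{x_1}\times\cdots\times O_{x_n}$ is dense in $Z$. Its image in $M$ is dense and consists of sheaves with the same $c_2$ as $F$ in $\CH^2(X)$. By Marian and Zhao \cite{MaZh}, such sheaves are rationally equivalent to $F$ as points of $M$.
\end{proof}

\end{document}
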